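\documentclass[a4paper]{article}
\usepackage{geometry,amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem*{rem}{Remark}

\newcommand{\q}{\mathfrak q}
\newcommand{\tr}{\mathfrak t}
\newcommand{\Q}{\mathcal Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\bD}{\mathbf D}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\sys}{\operatorname{sys}}

\title{A Local Limit Theorem for Random Quadrangulations\\ of Arbitrary Genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider a uniform rooted bipartite quadrangulation with $n$ faces and fixed genus $g\ge0$. Its distances are known to be approximated by those of a Brownian surface, with an error $o(n^{1/4})$. We show that the two spaces can be coupled so that the error between typical points is of order~$1$, which cannot be improved. This rests on a local limit theorem: up to a vanishing error in total variation, the matrix of graph distances between $k$ uniform vertices is the Brownian matrix rounded to a random lattice, which is read off the Brownian geodesics.

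In positive genus, we deduce that the whole marked length spectra agree up to a factor $1+O(n^{-1/4})$, and we obtain a local limit theorem for the face-width of uniform maps.

\medskip\noindent\textbf{Key words:} random map, Brownian surface, local limit theorem, coupling, geodesic.

\noindent\textbf{AMS Subject Classification:} 60F17, 60D05, 05C80.
\end{abstract}

\section{Introduction}

\subsection{Motivation}

This paper is about the accuracy with which a Brownian surface describes a large random map. By a map of genus $g$ we mean a finite graph drawn on the closed orientable surface of genus $g$, whose faces are discs, seen up to orientation-preserving homeomorphism. Our maps are rooted at an oriented edge. We write $\Q_n$ for the set of bipartite maps of genus $g$ with $n$ faces, all of degree~$4$, and $\q_n$ for a uniform element of $\Q_n$.

In the planar case, Chassaing and Schaeffer \cite{CS} found that distances in $\q_n$ are of order $n^{1/4}$. Le Gall \cite{LG07} obtained subsequential scaling limits, and their uniqueness was proved by Le Gall \cite{LG13} and Miermont \cite{Mi13}. In positive genus, Bettinelli \cite{Be10} constructed subsequential limits from the bijection of Chapuy, Marcus and Schaeffer \cite{CMS}, and then determined their topology \cite{Be12} and their geodesics to a typical point \cite{Be16}. Bettinelli and Miermont \cite{BM} removed the extraction. The limit is the \emph{Brownian surface} of genus $g$.

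These results play the part of a central limit theorem. They give distances up to $o(n^{1/4})$, and say nothing of the probability that several distances take prescribed integer values or satisfy a linear equation. Information at that precision has come from exact enumeration: it concerns two or three vertices of a planar quadrangulation \cite{BDG,BG08}, label profiles of trees \cite{BMJ}, or the shortest non-contractible loop through a given vertex of a torus \cite{Gu}. We know of no such formula for the distances between four or more vertices, where geodesics may cross, nor for the shortest non-contractible cycle.

We prove the corresponding local limit theorem, for any number of vertices and in any genus, without computing the limit law. It implies that the error $o(n^{1/4})$ can be replaced by $O(1)$ between typical points. To our knowledge, both statements are new even for $g=0$.

\subsection{Main results}

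The genus $g\ge0$ is fixed. We write $d$ for the graph distance of $\q_n$ and set
$$L=L_n:=(8n/9)^{1/4}.$$
The Brownian surface $(S,D,\mu)$ is the Gromov--Hausdorff--Prokhorov limit in law of $(V(\q_n),d/L)$ with its uniform measure \cite{BM}. The abbreviation w.h.p.\ means with probability tending to $1$.

\begin{thm}\label{main}
One can couple $\q_n$ with $S$, and construct a random probability measure $\pi_n$ on $V(\q_n)\times S$ whose marginals are the uniform measure and $\mu$, so that the following holds. If $(v,x)$ and $(w,y)$ are conditionally independent with law $\pi_n$, then
$$\lim_{K\to\infty}\ \sup_n\ \PP\big(|d(v,w)-L\,D(x,y)|>K\big)=0 .$$
\end{thm}

No coupling can make this error tend to $0$, since $d(v,w)$ is an integer and $D(x,y)$ has a density.

We now state the local limit theorem. Let $v_1,v_2,\dots$ be independent uniform vertices of $\q_n$, and let $x_1,x_2,\dots$ be independent points of law $\mu$. We call them \textbf{marked}. For $k\ge2$, put
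$$F_n:=\big(d(v_i,v_j)\big)_{1\le i<j\le k}\qquad\text{and}\qquad F:=\big(D(x_i,x_j)\big)_{1\le i<j\le k}.$$
There is a unique geodesic $\gamma_{ij}$ between $x_i$ and $x_j$, so any two of these geodesics have a connected intersection. The union of the $\gamma_{ij}$, $i<j\le k$, is therefore a finite graph, the \textbf{network}. Its \textbf{nodes} are $x_1,\dots,x_k$ and the endpoints of the pairwise intersections. For an edge $e$ of the network, let $a_e$ be the indicator vector of the pairs $(i,j)$ with $e\subset\gamma_{ij}$. Let $b_i$ be the indicator vector of the pairs containing $i$. We define the random lattice
$$\Lambda_k:=\sum_e 2\Z\,a_e+\sum_{i\le k}\Z\,b_i .$$
The vector $F=\sum_e\operatorname{length}(e)\,a_e$ lies in its linear span. The rank of $\Lambda_k$ need not be full. For instance, $\gamma_{13}$, $\gamma_{14}$, $\gamma_{23}$ and $\gamma_{24}$ share an edge with positive probability, and then $F_{13}+F_{24}=F_{14}+F_{23}$.

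To round a vector, order the pairs $(i,j)$ by increasing $j$. Let $\delta_r\ge0$ generate the group $\{y_r: y\in\Lambda_k,\ y_1=\dots=y_{r-1}=0\}$. For $y$ in the span of $\Lambda_k$, let $[y]$ be the unique point of $\Lambda_k$ such that $0\le y_r-[y]_r<\delta_r$ whenever $\delta_r>0$. As $\Lambda_k$ takes finitely many values, $\|y-[y]\|_\infty$ is at most a constant $K_k$.

\begin{thm}\label{llt}
Conditionally given $\Lambda_k$, the vector $F$ has a density on the span of $\Lambda_k$. One can couple $(\q_n,(v_i))$ with $(S,(x_i))$ so that, for every $k\ge2$,
$$\PP\big(F_n=[LF]\big)\xrightarrow[n\to\infty]{}1 .$$
In particular, the total variation distance between the laws of $F_n$ and $[LF]$ tends to $0$.
\end{thm}

When $g\ge1$, we also control all closed curves at once. For a nontrivial free homotopy class $c$, let $\ell_n(c)$ and $\ell(c)$ be the minimal lengths of a loop of class $c$ in $\q_n$ and in $S$. Let $\sys(\q_n)$ and $\sys(S)$ be their minima over $c$. Tutte's bijection maps $\Q_n$ onto the rooted maps of genus $g$ with $n$ edges, and turns $\sys/2$ into the \emph{face-width}, the least number of intersections of a map with a non-contractible curve. Bender, Gao and Richmond \cite{BGR} showed that it is typically large. Let $M_g(n,r)$ be the number of these maps with face-width $r$.

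\begin{thm}\label{spec}
Let $g\ge1$.
\begin{enumerate}
\item Under the coupling of Theorem~\ref{llt}, the fundamental groups of the two surfaces can be identified so that the following sequence is tight:
$$n^{1/4}\ \sup_c\Big|\frac{\ell_n(c)}{L\,\ell(c)}-1\Big| .$$
\item Almost surely, $S$ has a unique shortest non-contractible loop. Its length has a density $f_g$, and
$$\sum_{r\ge0}\bigg|\frac{M_g(n,r)}{|\Q_n|}-\int_{2r/L}^{2(r+1)/L}f_g\bigg|\xrightarrow[n\to\infty]{}0 .$$
\end{enumerate}
\end{thm}

\begin{rem}
Theorem~\ref{main} is about typical pairs. We obtain no bound on the error over all pairs of points, and no rate of convergence in Theorem~\ref{llt}.
\end{rem}

The proof of Theorem~\ref{llt} has two halves: $F_n$ belongs to $\Lambda_k$, and its law hardly changes under translations by vectors of $\Lambda_k$ of size $o(L)$. Section~\ref{coding} recalls the coding by $g$-trees. In Section~\ref{hubs} we show that discrete geodesics following the same edge of the network share a vertex. Section~\ref{nodes} studies the nodes and completes the first half. Section~\ref{stretch} shows how to change the length of one edge while preserving the law of the map. Theorems~\ref{main} and~\ref{llt} are proved in Section~\ref{proofs}, and Theorem~\ref{spec} in Section~\ref{closed}.

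Much of the argument relies on the confluence of geodesics, discovered by Le Gall \cite{LG10} and studied further in \cite{BG09,AKM,MQ}. The more specific ideas that we borrow are credited where they appear.

\section{The Chapuy--Marcus--Schaeffer bijection and its limit}\label{coding}

\subsection{The discrete coding}

Take a marked vertex $\rho$ as \textbf{base point}. The bijection of \cite{CMS} codes $(\q_n,\rho)$ by a uniform well-labeled $g$-tree, that is, a one-face map of genus $g$ with $n$ edges whose labels vary by at most $1$ along edges. Its vertex set is $V(\q_n)\setminus\{\rho\}$. Deleting leaves repeatedly leaves the \textbf{floor}, on which plane trees are grafted. For $g=0$, the floor is the root vertex.

Following \cite[Section 6]{Be10}, we number the corners from $0$ to $2n$ in facial order, starting at the beginning of the first forest. Intervals of corners are cyclic. We write $\tr(i)$ for the vertex of corner $i$, and normalize its label as $Z_n(i)=d(\tr(i),\rho)$. The contour function $C_n$ increases by $1$ when we move away from the floor, and decreases by $1$ otherwise.

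The edges of $\q_n$ join each corner to its \textbf{successor}, which is the next corner with a smaller label, or $\rho$ if there is none. Iterating gives the \textbf{successor geodesic} from a corner. Comparing two of them yields
\begin{equation}\label{bound}
d(\tr(i),\tr(j))\le Z_n(i)+Z_n(j)-2\min_{[i,j]}Z_n+2 .
\end{equation}
We use two facts about the law of the coding.
\begin{itemize}
\item[(P1)] Given the unlabeled $g$-tree and the label increments on the floor, the other increments are independent and uniform on $\{-1,0,1\}$.
\item[(P2)] Fix $\eps>0$. In the \textbf{free model}, we keep the labeled floor and the exploration up to time $2n\eps$, and let $C_n$ continue as a simple random walk, with fresh increments on new edges. (Labels are taken up to a constant, and the floor is prolonged by a path with decreasing labels.) Up to time $2n(1-\eps)$, the true law is contiguous with respect to the free one.
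\end{itemize}
For (P2), recall that the floor has length of order $\sqrt n$ when $g\ge1$. Given the labeled floor, and up to a bounded density due to the rooting, $C_n$ is a uniform first-passage bridge; for $g=0$ it is a uniform Dyck path. Contiguity then follows from the local limit theorem for random walks, as in \cite[Section 5.1]{Be10}.

\subsection{Couplings}

Let $X_n:=(\q_n,(v_i))$, $\bD_n:=(d(v_i,v_j)/L)_{i,j\ge1}$ and $\bD:=(D(x_i,x_j))_{i,j\ge1}$. The array $\bD$ determines the marked Brownian surface. A sequence of couplings of $X_n$ and $\bD$ is \textbf{good} if every entry of $\bD_n-\bD$ tends to $0$ in probability. An integrable function of $\bD$ can be approximated in $L^1$ by bounded Lipschitz functions of finitely many entries, and these may be evaluated at $\bD_n$ instead. This gives a transfer principle.
\begin{itemize}
\item[(T)] For integrable $\psi$, the quantity $\EE[\psi(\bD)\one_{\{X_n\in A\}}]$ has the same value under all good couplings, up to an error that tends to $0$ uniformly in $A$.
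\end{itemize}
To show that such a quantity tends to $0$, we may thus extract subsequences and choose the coupling. By tightness and Skorokhod's theorem, every subsequence has a further subsequence along which $\bD_n$ and the codings from all marked base points converge almost surely. We call this a \textbf{realization}. After one more extraction, any countable family of events that hold w.h.p.\ may be assumed to hold, each for all large $n$.

In a realization, we say that vertices $w_n$ converge to $y\in S$ if $d(w_n,v_i)/L\to D(y,x_i)$ for every $i$. Every sequence of vertices, or of geodesics, has a convergent subsequence. Our statements about convergent sequences also apply to subsequences.

\subsection{The limiting coding}

We still write $\rho$ for the limit of the base point. The following almost sure properties are proved in \cite{LG07,LGP,LG10} for $g=0$ and in \cite{Be10,Be12,Be16} for $g\ge1$.
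\begin{itemize}
\item[(B1)] $S$ is a geodesic space homeomorphic to the surface of genus $g$. The functions $C_n(2n\,\cdot)/\sqrt{2n}$ and $Z_n(2n\,\cdot)/L$ converge uniformly to $C$ and $Z$. Here $C$ is a concatenation of first-passage Brownian bridges (an excursion if $g=0$), and $Z$ is the head of the Brownian snake driven by $C$, shifted by the labels of the floor. There is a continuous surjection $p:\R/\Z\to S$ sending Lebesgue measure to $\mu$, with $\tr(i_n)\to p(s)$ whenever $i_n/2n\to s$. We call $D(p(s),\rho)=Z_s$ the \textbf{level} of $p(s)$.
\item[(B2)] Write $s\simeq t$ if $s$ and $t$ code the same point of the limiting $g$-tree. This holds whenever they are limits of two corners of one vertex. Let
$$D^\circ(s,t):=Z_s+Z_t-2\max\big(\min_{[s,t]}Z,\ \min_{[t,s]}Z\big).$$
Then $p(s)=p(t)$ if and only if $s\simeq t$ or $D^\circ(s,t)=0$. No time is a one-sided local minimum of both $C$ and $Z$, so no time takes part in identifications of both kinds.
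\item[(B3)] For $0\le h\le Z_s$, let $\Gamma_s(h)$ be the image under $p$ of the first time after $s$ at which $Z=h$. The geodesics to $\rho$ are exactly the paths $\Gamma_s$.
\end{itemize}
The \textbf{skeleton} is the set of points $p(s)$ such that $s\simeq t$ for some $t\ne s$. When $g\ge1$, it contains the limits of floor vertices. A time $s$, or the point $p(s)$, is \textbf{regular} if $p(s)$ has no other preimage. Almost every time is regular. Hence the marked points are regular, and their preimages are dense. We fix a countable dense set $\mathcal D\subset(0,1)$ of times that are almost surely regular.

A \textbf{subtree} is an excursion interval $[u,v]$ of $C$ above a rational height, with $C_u>\min_{[0,u]}C$. There are countably many of them. A time that is not a one-sided local minimum of $C$ is interior to arbitrarily short subtrees. Let $\N_0$ be the excursion measure of the Brownian snake. The description in (B1) gives:
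\begin{itemize}
\item[(B4)] The labeled trees carried by $m$ disjoint subtrees, together with the differences of their root labels, have a law that is absolutely continuous with respect to $\N_0^{\otimes m}\otimes\mathrm{Leb}$.
\end{itemize}
In particular, the local minima of $Z$ have distinct values. Since $\Gamma_s(h)$, for $h<Z_s$, only depends on the component of $\{Z>h\}$ containing $s$, we obtain the usual picture of geodesics.
\begin{itemize}
\item[(G1)] A point outside the skeleton has a unique geodesic to $\rho$. The interior points of a geodesic to $\rho$ are neither regular nor in the skeleton.
\item[(G2)] Let $y$ be outside the skeleton and $h<D(y,\rho)$. All geodesics to $\rho$ from points close enough to $y$ agree with that of $y$ at levels at most $h$. Finitely many geodesics to $\rho$ always share a final arc.
\item[(G3)] If two geodesics to $\rho$ arrive at $z\ne\rho$ along different germs of arcs, then $z=p(t)$ for a local minimum $t$ of $Z$. We call $z$ a \textbf{junction}. Geodesics to $\rho$ arrive at $z$ along exactly two germs, the \textbf{branches}, and leave along a third one, the \textbf{trunk}. If $t$ minimizes $Z$ on a subtree $[u,v]$, the branches are those of $\Gamma_u$ and $\Gamma_v$.
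\end{itemize}

\section{Common vertices of discrete geodesics}\label{hubs}

In this section and the next one, we work in a realization and all statements hold almost surely. The first lemma adapts a covering argument used by Curien, M\'enard and Miermont \cite{CMM} for the uniform infinite planar quadrangulation.

\begin{lem}\label{forced}
Fix a base point $\rho$, levels $0<h<h'$ and a component $I$ of $\{Z>h'\}$. There exist vertices $z_n$, with $hL\le d(z_n,\rho)\le h'L$ for large $n$, having the following property. If $w_n$ converges to a point $y\in p(I)$ outside the skeleton, then for large $n$ every geodesic from $w_n$ to $\rho$ passes through $z_n$.
\end{lem}

\begin{proof}
Increasing $h$ slightly, we assume $h\neq Z_0$. Let $I'$ be the component of $\{Z>h\}$ containing $I$. Choose $s,u\in\mathcal D$ with $I\subset[s,u]\subset I'$, and with $u$ so close to the right end of $I'$ that time $0$ does not lie between them. Put $\alpha:=\lfloor2ns\rfloor$ and $\beta_0:=\lfloor2nu\rfloor$. For $i\ge1$, let $\tau_i$ be the successor of $\beta_{i-1}$, and let $\beta_i+1$ be the first later time at which $C_n<C_n(\tau_i)$. Then $Z_n(\tau_i)=Z_n(\beta_i)=Z_n(\beta_0)-i$.

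\smallskip
1) Call $k$ \emph{uncovered} if $\tau_k$ is the first corner after $\beta_0$ with label $Z_n(\beta_0)-k$. This means that $i+\Delta_i<k$ for $1\le i<k$, where
$$\Delta_i:=Z_n(\tau_i)-\min_{[\tau_i,\beta_i]}Z_n .$$
In the free model, the intervals $[\tau_i,\beta_i]$ code independent labeled critical geometric Galton--Watson trees. By \cite{BDG}, $\PP(\Delta_i<m)=\frac{m(m+3)}{(m+1)(m+2)}$. The uncovered indices thus form a renewal process, and
$$\PP(k\text{ is uncovered})=\prod_{m=1}^{k-1}\frac{m(m+3)}{(m+1)(m+2)}\xrightarrow[k\to\infty]{}\frac13 .$$
Its gaps have finite mean, so the largest one among the first $O(L)$ indices is $o(L)$. Whether $k$ is uncovered is decided when its label is first reached. By (P2), the same conclusion holds in the true model for the labels reached before time $2n(1-\eps)$, and we may assume this for all $u\in\mathcal D$ and rational $\eps$.

Let $r:=\min_{[s,u]}Z\in(h,h']$. We choose an uncovered $k$ such that $Z_n(\tau_k)/L\to(h+r)/2$, and set $z_n:=\tr(\tau_k)$. All labels on $[\alpha,\tau_k)$ exceed that of $z_n$.

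\smallskip
2) Let $A:=[\alpha,\beta_0]\cup\bigcup_{1\le i<k}[\tau_i,\beta_i]$. Labels in a gap $(\beta_{i-1},\tau_i)$ are at least $Z_n(\beta_{i-1})$, so a gap contains no successor of a corner of $A$. These successors therefore lie in $A\cup\{\tau_k\}$.

Consider a vertex with one corner in $A$ and another outside $A$. If the first lies in $[\tau_i,\beta_i]$, the vertex is $\tr(\tau_i)$, and its label is too small to appear in the earlier gaps. So in all cases the vertex is on the floor, or has corners both inside and outside $[\alpha,\beta_0]$, or has corners on both sides of $\beta_0$. (For $g=0$, the floor vertex falls under the last two cases.) Such vertices can only converge to $p(s)$, to $p(u)$ or to a skeleton point. By (G1), the geodesic of $y$ contains none of these points. Hence, for large $n$, no geodesic from $w_n$ to $\rho$ visits such a vertex.

All preimages of $y$ lie in $I$, so the corners of $w_n$ lie in $A$. Each step of a geodesic to $\rho$ leads from a corner to its successor. By induction, the geodesic only visits vertices whose corners all lie in $A$ until it reaches $z_n$.
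\end{proof}

We now treat arbitrary geodesics. The four auxiliary geodesics in the proof are a discrete version of the X-shaped configurations of Miller and Qian \cite{MQ}.

\begin{prop}\label{hub}
Let $\sigma$ be a nontrivial closed arc in the interior of some $\gamma_{ij}$. There exist vertices $z_n$, whose limit points lie in $\sigma$, with the following property. If geodesics $\eta_n$ of $\q_n$ converge to a path containing a neighborhood of $\sigma$ in $\gamma_{ij}$, then $\eta_n$ passes through $z_n$ for large $n$.
\end{prop}

We call $z_n$ a \textbf{hub} of $\sigma$.

\begin{proof}
Lemma~\ref{forced} gives vertices $z_n$, with limit points in $\sigma$, lying on all geodesics from $v_i$ to $v_j$. Say that a pair $(a,b)$ is \emph{served} if $\gamma_{ab}$ contains a neighborhood of $\sigma$ in $\gamma_{ij}$ and, for large $n$, all geodesics between $v_a$ and $v_b$ contain $z_n$.

\smallskip
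1) If $(a,b)$ is served and $\gamma_{a'b}$ contains a neighborhood of $\sigma$, then $(a',b)$ is served. Indeed, Lemma~\ref{forced} with base point $x_b$ gives a vertex $z'_n$ through which all geodesics from $v_a$ or $v_{a'}$ to $v_b$ pass before reaching $\sigma$. Every geodesic from $z'_n$ to $v_b$ is the end of a geodesic from $v_a$, so it contains $z_n$.

\smallskip
2) We shorten $\eta_n$ so that it converges to an arc $[y,y']$ in the interior of $\gamma_{ij}$, with $x_i,y,\sigma,y',x_j$ in this order. Take $x_j$ as base point and a level $r$ strictly between $y$ and $\sigma$. Let $I$ be the component of $\{Z>r\}$ containing the preimages of $y$. Choose marked points $x_a$ and $x_b$ whose preimages lie in $I$ and enclose those of $y$. Let $[\alpha,\beta]$ be the corresponding interval between a corner of $v_a$ and a corner of $v_b$. By 1), the pairs $(a,j)$ and $(b,j)$ are served.

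The path $\eta_n$ starts at a vertex with all its corners in $[\alpha,\beta]$ and ends at a vertex with none. As in the previous proof, it avoids the vertices having corners both inside and outside. It therefore uses an edge from a corner to its successor, exactly one of which lies in $[\alpha,\beta]$. If the successor is inside, it belongs to the successor geodesic from $\alpha$; otherwise it belongs to the one from $\beta$. Its label is at least $rL-o(L)$. So $\eta_n$ contains a vertex $w_n\neq z_n$ of a geodesic from $v_a$ or $v_b$ to $z_n$.

\smallskip
3) We do the same at the other end, with base point $x_i$, and obtain marked points $x_c,x_d$ and a vertex $w'_n$. This time we take their preimages near the two ends of the relevant component, so that $x_c$ and $x_d$ are close to a point of $\gamma_{ij}$ between $\sigma$ and $y'$. By (G2) with base points $x_a$ and $x_b$, and by 1), the four pairs in $\{a,b\}\times\{c,d\}$ are served.

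Suppose for instance that $w_n$ comes from $a$ and $w'_n$ from $c$. Joining the two geodesics at $z_n$ gives a geodesic from $v_a$ to $v_c$ through $w_n$, $z_n$ and $w'_n$. Replace its part between $w_n$ and $w'_n$ by that of $\eta_n$. The result is again a geodesic from $v_a$ to $v_c$, so it contains $z_n$, necessarily in the new part.
\end{proof}

\section{The nodes of the network}\label{nodes}

Hubs express $F_n$ as sums of distances across the nodes of the network. We must show that these distances behave as if the nodes were vertices. For this we need two properties of junctions.

\subsection{Junctions}

\begin{lem}\label{junction}
Fix a base point. Let $z$ be a junction of level $h$, with branches $\Gamma_u$ and $\Gamma_v$. Let $x$ be a marked point, and put $f(r):=\min\big(D(x,\Gamma_u(r)),D(x,\Gamma_v(r))\big)$.
\begin{enumerate}
\item The function $f$ is differentiable at $h$. If $f(r)-r$ is constant on a right neighborhood of $h$, then it is constant on a neighborhood of $h$.
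\item We have $\liminf_{r\downarrow h}D(\Gamma_u(r),\Gamma_v(r))/(r-h)=0$.
\end{enumerate}
\end{lem}

\begin{proof}
1) We may assume that $x=x_l$ is not the base point. We take the subtree $[u,v]$ so short that it contains neither the zero of $Z$ nor the preimage of $x$, and a second subtree $[u',v']\subset(u,v)$ with $h=\min_{[u,v]}Z=\min_{[u',v']}Z$. There are countably many such pairs, so we fix one. These subtrees are limits of discrete subtrees, with roots $o$ and $o'$, which are selected without looking at the labels.

Let $\Gamma^1$ and $\Gamma^2$ be the successor geodesics from the first and last corners of $o$, indexed by labels. Erase the descendants of $o$. The new $g$-tree codes a quadrangulation $\q^-$, with distance $d^-$, in which $\Gamma^2$ is still a successor geodesic. We claim that
\begin{equation}\label{erase}
\min\big(d(v_l,\Gamma^1(j)),\,d(v_l,\Gamma^2(j))\big)=d^-(v_l,\Gamma^2(j)).
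\end{equation}
Send each descendant of $o$ to the vertex of $\Gamma^2$ with the same label, or to $o$ if there is none, and fix the other vertices. This sends every edge of $\q_n$ to an edge or a vertex of $\q^-$, so the left-hand side is at least the right-hand side. Conversely, a geodesic of $\q^-$ from $v_l$ to $\Gamma^2(j)$ may be chosen to follow $\Gamma^2$ once it has hit it. Its initial part lifts to a path of $\q_n$ ending on $\Gamma^1$ or on $\Gamma^2$, and we continue along that geodesic. This proves \eqref{erase}.

Seen as a function of the distance to $o$ along $\Gamma^2$, the right-hand side of \eqref{erase} does not depend on the label increments between $o$ and $o'$. These are of order $\sqrt n$ in number, and their sum shifts all the labels above $o'$. By (P1), given everything else, the minimal label above $o'$ minus the label of $o$ has point masses $O(1/L)$. In the limit, $\min_{[u',v']}Z-Z_u$ therefore has a conditional density given the rescaled limit of the right-hand side of \eqref{erase}, which is $r\mapsto f(Z_u-r)$. The function $f$ is Lipschitz. Its points of non-differentiability, and the endpoints of the maximal intervals on which $f(r)-r$ is constant, form a Lebesgue null set. Hence $h$ avoids this set.

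\smallskip
2) By (B4), we may work under $\N_0$, and we shift the labels so that their minimum is $0$. We use the decomposition of Le Gall \cite[Theorems 5 and 6]{LG15}. Read from the minimum toward the root, the labels on the ancestral line form a Bessel process $R$ of dimension $9$ started at $0$, stopped at a last passage time. Given $R$, the trees branching off this line form a Poisson measure of intensity $4\,d\theta\,\N_{R_\theta}(\,\cdot\,;\min>0)$, where $\N_a(\min\le b)=\frac32(a-b)^{-2}$.

Continue $R$ and the Poisson measure for all times. Let $E_\theta$ be the event that, after time $\theta$, both $R$ and all the trees stay above $(1-\eps)R_\theta$. By scaling, $\PP(E_\theta)$ does not depend on $\theta$. It is positive: with positive probability $R$ stays above $(1-\eps/2)R_\theta$, and then the expected number of offending trees,
$$6\int_\theta^\infty\Big(\big(R_t-(1-\eps)R_\theta\big)^{-2}-R_t^{-2}\Big)\,dt,$$
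is finite because $\EE[R_t^{-3}]=O(t^{-3/2})$. The event that $E_\theta$ occurs for arbitrarily small $\theta$ thus has positive probability. It only depends on the germ at $\theta=0$, so it has probability $1$ by the zero-one laws of Kolmogorov and Blumenthal.

On $E_\theta$, the two geodesics from the ancestor at time $\theta$ have joined $\Gamma_u$ and $\Gamma_v$ by the level $r=h+(1-\eps)R_\theta$. Then $D(\Gamma_u(r),\Gamma_v(r))\le2\eps R_\theta$, and $\eps$ is arbitrary.
\end{proof}

\subsection{The distance matrix lies in the lattice}

Fix $k$, and let $z$ be a node of the network that is not marked. Its \textbf{arms} are the germs of edges at $z$. Let $H_z$ be the graph whose vertices are the arms, two arms being adjacent when some $\gamma_{ij}$, $i<j\le k$, uses both. On the sphere, the absence of triangles in $H_z$ also follows from a theorem of Mourichoux \cite{Mo}.

\begin{lem}\label{forest}
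The graph $H_z$ has no cycle.
\end{lem}

\begin{proof}
Suppose that arms $a$ and $b$ are both adjacent to $c$. Let $x_i$ and $x_j$ be the endpoints, on the sides of $a$ and $b$, of the corresponding geodesics. Take a marked point $\rho$ close to an interior point of the edge of $c$. By (G2) with base points $x_i$ and $x_j$, the geodesics from these two points to $\rho$ arrive at $z$ along $a$ and $b$ and leave along $c$. For the base point $\rho$, the node $z$ is thus a junction with branches $a,b$ and trunk $c$. We distinguish three kinds of cycles.

\smallskip
1) \emph{Odd cycles.} Let $x$ be a marked point. Each arm $c$ of the cycle is a trunk. By Lemma~\ref{junction}(1), the function $D(x,\cdot)$ has an outward derivative $\partial_c=-f'(h)$ along it. If $a$ and $b$ are the neighbors of $c$, Lemma~\ref{junction}(2) gives $\partial_a=\partial_b$, so both are equal to $f'(h)=-\partial_c$. Along an odd cycle, all these derivatives must vanish. This is false when $x$ is an endpoint of a geodesic that uses an arm of the cycle.

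\smallskip
2) \emph{Cycles of length $4$.} Let $a$ and $b$ be adjacent to both $c$ and $c'$. Let $x$ be the base point constructed above for the trunk $c'$. The function $D(x,\cdot)$ increases at unit speed along $a$ and $b$. By Lemma~\ref{junction}(1) for the trunk $c$, it decreases at unit speed along $c$. So there is a geodesic from $x$ to $z$ arriving along $c$, besides the one arriving along $c'$. Both extend to $x_i$, which contradicts uniqueness.

\smallskip
3) \emph{Longer even cycles.} We first show that the branches $a$ and $b$ are consecutive in the cyclic order of the arms around $z$. Let $[u,v]$ be a subtree as in (G3), and let $O:=p([u,v])\setminus(\Gamma_u\cup\Gamma_v)$. By (B2), a point of $p([u,v])$ with a preimage outside $(u,v)$ lies on $\Gamma_u\cup\Gamma_v$. So $O$ is open, and near $z$ its boundary is contained in the two branches. It accumulates at $z$, because regular times are dense.

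Every point of $p([u,v])$ has a geodesic to $\rho$ through $z$. If an edge at $z$ contains such a point, then following this edge to $z$ and then the trunk gives a geodesic to $\rho$; by (G3), the corresponding arm is $a$ or $b$. Hence $O$ contains one of the sectors delimited by the arms, and this sector is bounded by $a$ and $b$.

Now take every second arm of a cycle of length $2m\ge6$. Each of these $m$ arms is consecutive to two of the others, so there is no further arm at $z$. This is absurd.
\end{proof}

\begin{prop}\label{inlattice}
Under any good coupling, $F_n\in\Lambda_k$ w.h.p.
\end{prop}

\begin{proof}
By (T), we may work in a realization. Choose a hub $z_e$ in each edge $e$ of the network. For large $n$, a geodesic from $v_i$ to $v_j$ visits in order the hubs of the edges of $\gamma_{ij}$. Let $\kappa:V(\q_n)\to\{0,1\}$ be a proper coloring.

At a node $z$ that is not marked, we choose integers $\lambda_{z,e}\equiv\kappa(z_e)\pmod2$ such that
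$$\lambda_{z,e}+\lambda_{z,e'}=d(z_e,z_{e'})\qquad\text{whenever $e$ and $e'$ are adjacent in }H_z .$$
This is possible by Lemma~\ref{forest}: fix one value in each component of $H_z$ and propagate, the parities being right because $\q_n$ is bipartite. No geodesic of the network has a marked point in its interior. At $x_i$, we put $\lambda_{x_i,e}:=d(v_i,z_e)-\kappa(v_i)$, which also has the parity of $\kappa(z_e)$. The sum $\lambda_e$ of the two integers attached to the ends of $e$ is then even, and
$$F_n=\sum_e\lambda_e\,a_e+\sum_{i\le k}\kappa(v_i)\,b_i\in\Lambda_k .$$
\end{proof}

\section{Stretching a geodesic}\label{stretch}

Let $U$ be uniform on $[0,1]$ and independent of $X_n$. We now change the distance between $v_1$ and $v_2$ by altering the map near the point at fraction $U$ of their geodesic.

\begin{prop}\label{knob}
Let $m_n=o(L)$ be integers. There exist numbers $\eps_n\to0$ and pairs $(X'_n,U')$, with the same law as $(X_n,U)$, such that the following holds w.h.p.
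\begin{enumerate}
\item The maps $\q_n$ and $\q'_n$ have the same vertices and the same marked vertices, $|U-U'|\le\eps_n$, and $d'(v_1,v_2)=d(v_1,v_2)+2m_n$.
\item There is a vertex $o$ on a geodesic of $\q_n$ from $v_1$ to $v_2$, with $|d(v_1,o)-Ud(v_1,v_2)|\le1$, such that the edges belonging to only one of the two maps have their endpoints within distance $\eps_nL$ of $o$, in both maps.
\end{enumerate}
\end{prop}

\subsection{Miermont's bijection}

We use the bijection with which Miermont \cite{Mi09} proved the uniqueness of typical geodesics. Consider the quadruples $(\q,v_1,v_2,j)$ with $\q\in\Q_n$ and $1\le j<d(v_1,v_2)$. They are in two-to-one correspondence with the rooted maps of genus $g$ having $n$ edges and two ordered faces, and carrying labels $l$, defined up to a constant, that vary by at most $1$ along edges.

To recover $\q$, put $v_i$ in the $i$-th face, give it the minimal label of that face minus $1$, and join every corner to its successor within its face. Inequality \eqref{bound} holds in each face, and $d(v,v_i)=l(v)-l(v_i)$ for $v$ incident to the $i$-th face. A path from $v_1$ to $v_2$ must meet the \textbf{interface}, the set of vertices incident to both faces. If $o$ minimizes $l$ on the interface, it thus lies on a geodesic, and
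\begin{equation}\label{twosource}
d(v_1,v_2)=2\,l(o)-l(v_1)-l(v_2),\qquad j=l(o)-l(v_1).
\end{equation}
Let $\PP^*$ be the uniform law on these objects.

\subsection{Proof of Proposition~\ref{knob}}

1) \emph{The shape of the two-face map.} Deleting leaves repeatedly leaves a floor. For $g\ge1$, it consists of chains joining vertices of degree at least $3$. By Euler's formula there are at most $6g$ chains, and $2g+1$ of them lie outside a spanning tree $T$. Fix their arrangement and their lengths $\sigma_e$, with sum $\sigma$. There are $2\sigma\binom{2n}{n-\sigma}$ ways to choose the forest of $2\sigma$ grafted trees and a root. The label increments must sum to $0$ along $2g+1$ independent cycles. The number of labeled maps is therefore at most a constant times
\begin{equation}\label{count}
12^n\,\frac{\sigma}{\sqrt n}\,e^{-\sigma^2/2n}\prod_{e\notin T}\sigma_e^{-1/2}.
\end{equation}
For $g=0$, the floor is a cycle. We view it as a single chain, starting at the tree that contains the root, and \eqref{count} holds without the factor $\sigma$.

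The sum of these bounds is $O(12^nn^{5g/2-1/4})$. The terms in which some $\sigma_e$ lies outside $[\eps\sqrt n,\sqrt n/\eps]$ contribute $O(\sqrt\eps\,12^nn^{5g/2-1/4})$. On the other hand, the number of quadruples is
$$|\Q_n|\,(n+2-2g)^2\,\EE\big[(d(v_1,v_2)-1)^+\big].$$
We have $|\Q_n|\sim t_g\,n^{5(g-1)/2}12^n$ for a positive constant $t_g$ (see \cite{CMS,Be10}), and by Fatou's lemma the expectation is at least of order $L$. So it is exactly of order $L$, and the $\sigma_e/\sqrt n$ are tight in $(0,\infty)$ under $\PP^*$. Counting the possible values of $j$ also gives
\begin{equation}\label{margin}
\PP^*\big(\min(j,\,d(v_1,v_2)-j)\le\eps L\big)=O(\eps).
\end{equation}

We may thus condition on the unlabeled floor and assume that the $\sigma_e/\sqrt n$ have positive limits. By the local limit theorem for random walks, the total label increments along the chains are $O(L)$ in probability. Given these, the chains carry independent Motzkin bridges, which converge to Brownian bridges after rescaling. Independently, the grafted trees form a uniform well-labeled forest, whose label process converges as well; see \cite[Section 5]{Be10} for both facts. In particular, for each $\eta>0$, the number of trees in which labels vary by more than $\eta L$ is tight.

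\smallskip
2) \emph{Shifting a block.} Cut each chain of the interface into $M$ blocks of almost equal lengths, and choose integers $s_n$ with $1+m_n^2\ll s_n\ll\sqrt n$. Fix a block $J$. Condition on all the label increments except those on the first $s_n$ and last $s_n$ edges of $J$. Since $J$ lies on a cycle, the sum $\Sigma$ of the remaining increments is determined, and $\Sigma/\sqrt{s_n}$ is tight.

Let $P$ be the law of a sum of $s_n$ independent increments. The sum over the first $s_n$ edges has a conditional law proportional to $P(x)P(\Sigma-x)$. By the local limit theorem, this law is within $o(1)$ in total variation of its translate by $m_n$. We can therefore resample the two ends of $J$ so that, w.h.p., all labels in the middle part of $J$ are shifted by exactly $m_n$. Trees are shifted with their roots. The new labeling $l^J$ has the same law as $l$, and $\|l-l^J\|_\infty/L\to0$ in probability.

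Let $J(l)$ be the first block containing a minimum of $l$ on the interface, and put $l':=l^{J(l)}$. In the limit, this minimum is attained at a single point, which is not the end of a block. Hence, for every $J$, the events $\{J(l)=J\}$ and $\{J(l^J)=J\}$ differ by an event of probability $o(1)$. Uniformly in $A$,
$$\PP^*(l'\in A)=\sum_J\PP^*\big(J(l^J)=J,\ l^J\in A\big)+o(1)=\PP^*(l\in A)+o(1).$$
For the same reason, the minimum on the interface has w.h.p.\ been shifted by exactly $m_n$.

\smallskip
3) \emph{The effect on the quadrangulation.} Let $B$ be the set of inner vertices of $J(l)$, together with the trees grafted on them. The trees are exchangeable and independent of $J(l)$. So, given $\eta>0$, we can take $M$ so large that with probability at least $1-\eta$, for large $n$, all values of $l$ and $l'$ on $B$ are within $\eta L$ of $l(o)$. By \eqref{margin}, except with probability $O(\eta)$, the minimal labels of the two faces are then unchanged and attained outside $B$. Now \eqref{twosource} gives $d'(v_1,v_2)=d(v_1,v_2)+2m_n$ and $j'=j+m_n$.

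In each face, the corners of $B$ form an interval that contains a corner of $o$. The successor of a corner is the same for $l$ and $l'$, unless this corner or one of its two successors belongs to that interval. In that case, each of the three corners has a label within $\eta L+1$ of $l(o)$, and is joined to the interval by a stretch of the face on which labels are at least $l(o)-\eta L-1$. By \eqref{bound}, they are at distance $O(\eta L)$ from $o$ in both quadrangulations. We now let $\eta$ tend to $0$ slowly with $n$.

\smallskip
4) \emph{Removing the bias.} Under the original law, put $j:=\lceil U(d(v_1,v_2)-1)\rceil$. Outside an event of probability $o(1)$, the law of the quadruple has density $c_nL/(d(v_1,v_2)-1)$ with respect to $\PP^*$, where $c_n$ is of order $1$. This density is tight under the original law. Once truncated at any fixed height, it is changed by $o(1)$ in probability by our transformation. So the conclusions above still hold w.h.p.\ under the original law, and this law is preserved up to $o(1)$ in total variation.

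We keep the other marked vertices, and take $U'$ uniform among the values that give $j'$. A last modification, on an event of probability $o(1)$, makes the two laws equal.\qed

\section{Proof of Theorems~\ref{main} and~\ref{llt}}\label{proofs}

\subsection{From weak to local convergence}

The following lemma is a form of the Kolmogorov--Riesz compactness argument.

\begin{lem}\label{riesz}
Let $\Lambda$ be a lattice generated by $u_1,\dots,u_r$, and let $Q$ be a bounded fundamental domain of $\Lambda$ in its span $W$. Let $\nu_n$ be random subprobability measures on $\Lambda$ such that $\nu_n(L\,\cdot)$ converges weakly, in probability, to a random measure $\nu$ on $W$. Suppose that $\EE\|\nu_n-\nu_n(\cdot+m_nu_i)\|_1\to0$ for every $i$ and all integers $m_n=o(L)$. Then $\nu$ almost surely has a density, and
$$\EE\sum_{x\in\Lambda}\big|\nu_n(x)-\nu\big((x+Q)/L\big)\big|\to0 .$$
\end{lem}

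\begin{proof}
Let $\phi_n$ be the density obtained by spreading each mass $\nu_n(x)$ uniformly over $(x+Q)/L$. A translate of $Q$ meets a bounded number of cells, so the hypothesis gives
$$\lim_{\eps\to0}\ \limsup_n\ \sup_{|y|\le\eps}\EE\|\phi_n-\phi_n(\cdot+y)\|_1=0 .$$
Let $\kappa_\eps$ be a smooth probability density on $W$ supported in the ball of radius $\eps$. By weak convergence, $\EE\|\phi_n*\kappa_\eps-\nu*\kappa_\eps\|_1\to0$. Hence $\limsup_n\EE\|\phi_n-\nu*\kappa_\eps\|_1$ tends to $0$ with $\eps$. The family $\nu*\kappa_\eps$ is therefore Cauchy in $L^1$, and its limit $\phi$ is a density of $\nu$ with $\EE\|\phi_n-\phi\|_1\to0$. It remains to integrate over the cells.
\end{proof}

\subsection{Moving one vertex}

We need a localized version of the local limit theorem for label profiles of Bousquet-M\'elou and Janson \cite{BMJ}.

\begin{lem}\label{profile}
\begin{enumerate}
\item Let $m_n=o(L)$ be integers. One can construct two vertices $v$ and $v'$, each uniform given $X_n$, such that $d(v,v')/L\to0$ in probability and $d(v',v_1)=d(v,v_1)+m_n$ w.h.p.
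\item Under any good coupling, one can construct a vertex $v$ and a point $x$, respectively uniform and of law $\mu$ given $(X_n,\bD)$, such that $d(v,v_i)/L-D(x,x_i)\to0$ in probability for every $i$, and $d(v,v_1)=\lfloor LD(x,x_1)\rfloor$ w.h.p.
\end{enumerate}
\end{lem}

\begin{proof}
Take $v_1$ as base point and write $m=m_n$. Fix a closed interval $J\subset(0,1)$. Let $N(r)$ be the number of vertices with label $r$ whose first corner lies in $2nJ$. Then
$$\sum_r\big(N(r)-N(r+m)\big)^2=\sum_{i,j}\big(2\cdot\one_{\{\Delta_{ij}=0\}}-\one_{\{\Delta_{ij}=m\}}-\one_{\{\Delta_{ij}=-m\}}\big),$$
where $i,j$ range over these first corners and $\Delta_{ij}:=Z_n(j)-Z_n(i)$.

For $i\le j$, let $H:=C_n(j)-\min_{[i,j]}C_n$. By (P1), given the unlabeled $g$-tree, $\Delta_{ij}$ is a sum of $H$ independent increments and of an independent variable. With $\bar H:=\max(H,1)$, the conditional expectation of the corresponding term is at most a constant times
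$$\min\big(\bar H^{-1/2},\,|m|\,\bar H^{-1}\big)\le|m|^{1/2}\,\bar H^{-3/4}.$$
In the free model, $H$ is a reflected random walk, and $\EE[\bar H^{-3/4}]=O((j-i+1)^{-3/8})$. By (P2), the sum of squares is thus $O(|m|^{1/2}n^{13/8})$ in probability. There are $O(L)$ labels, so the Cauchy--Schwarz inequality gives, in probability,
\begin{equation}\label{smoothprofile}
\sum_r|N(r)-N(r+m)|=O\big(n\,(|m|/L)^{1/4}\big)=o(n).
\end{equation}

Let $\chi:\R^k\to[0,1]$ be Lipschitz. Weight each vertex $v$ by $\chi((d(v,v_i)/L)_{i\le k})/|V(\q_n)|$, and let $\nu_n^\chi$ be the image of this measure under $d(\cdot,v_1)$. Define $\nu^\chi$ similarly on $S$. By \eqref{bound}, the weight is almost constant on short intervals of corners. So \eqref{smoothprofile} gives $\EE\|\nu^\chi_n-\nu^\chi_n(\cdot+m)\|_1\to0$. Under a good coupling, the law of large numbers for the marked points shows that $\nu_n^\chi(L\,\cdot)\to\nu^\chi$ in probability. Lemma~\ref{riesz} then shows that $\nu_n^\chi$ is close in $\ell^1$ to $r\mapsto\nu^\chi([r,r+1)/L)$.

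Finally, take a finite Lipschitz partition of unity $(\chi_a)$ on $\R^k$ whose functions have small supports, except for one that vanishes on a large ball. For each $a$ and $r$, match as much as possible of the mass $\nu_n^{\chi_a}(r)$ with $\nu_n^{\chi_a}(r+m)$ for the first statement, or with $\nu^{\chi_a}([r,r+1)/L)$ for the second. The remaining mass is $o(1)$ and is matched arbitrarily. We conclude by letting $k$ grow and the partition become finer, slowly with $n$.
\end{proof}

\subsection{Translation invariance}

\begin{prop}\label{shift}
Fix $k$ and a vector $u$. Let $E$ be an event, measurable with respect to $\bD$, on which $u$ is one of the vectors $2a_e$ or $b_i$. Under any good coupling, for all integers $m_n=o(L)$,
$$\sup_A\big|\PP(E,\ F_n\in A)-\PP(E,\ F_n+m_nu\in A)\big|\to0 .$$
\end{prop}

\begin{proof}
By (T), we work in a realization.

\smallskip
1) Suppose that $u=2a_e$. After relabeling, we may assume that $u_{12}=2$. Let $X'_n$ be given by Proposition~\ref{knob}. Then $|d-d'|\le2\eps_nL$, and $o$ converges to the point $y$ at fraction $U$ of $\gamma_{12}$. Let $G$ be the event that $y$ is interior to an edge $e$ with $2a_e=u$. We claim that, on $G$ and for large $n$,
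\begin{equation}\label{exactshift}
F'_n=F_n+m_nu .
\end{equation}

Consider two sequences of vertices converging to the ends of a subarc of some $\gamma_{ij}$ that avoids $y$. Their geodesics, in either map, converge to this subarc and avoid the modified edges. So $d$ and $d'$ agree on them. This proves \eqref{exactshift} for the pairs with $e\not\subset\gamma_{ij}$.

Now take hubs $z^-$ and $z^+$ of two arcs of $e$, one on each side of $y$, and suppose that $e\subset\gamma_{ij}$. By the previous remark, the parts near these arcs of a $\q'_n$-geodesic from $v_i$ to $v_j$ are geodesics of $\q_n$. By Proposition~\ref{hub}, geodesics from $v_i$ to $v_j$ pass through $z^-$ and $z^+$ in both maps. Their outer parts have the same lengths, so
$$d'(v_i,v_j)-d(v_i,v_j)=d'(z^-,z^+)-d(z^-,z^+).$$
The right-hand side does not depend on $(i,j)$, and the pair $(1,2)$ shows that it equals $2m_n$. This proves \eqref{exactshift}.

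Let $\psi(\bD,U):=\one_E\one_G/\PP(G\mid\bD)$, which is well defined on $E$ and has conditional mean $\one_E$ given $\bD$. The pairs $(X_n,U)$ and $(X'_n,U')$ have the same law and the same limit $(\bD,U)$. The approximation that gave (T) thus yields, uniformly in $A$,
$$\EE\big[\psi\,\one_{\{F_n\in A\}}\big]=\EE\big[\psi\,\one_{\{F'_n\in A\}}\big]+o(1)=\EE\big[\psi\,\one_{\{F_n+m_nu\in A\}}\big]+o(1).$$
We conclude by integrating over $U$.

\smallskip
2) Suppose that $u=b_i$, and choose $j\le k$ different from $i$. We apply Lemma~\ref{profile}(1) to the marked vertices other than $v_i$. It allows us to replace $v_i$ by a vertex $v'$ that also converges to $x_i$, with $d(v',v_j)=d(v_i,v_j)+m_n$, without changing the law of $X_n$. By (G2), the geodesics of the network starting from $x_i$ share an initial arc. All geodesics from $v_i$ or $v'$ to the other $k-1$ vertices pass through a hub of this arc. So every distance from $v_i$ is shifted by $m_n$, and (T) concludes.
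\end{proof}

\subsection{Proof of Theorem~\ref{llt}}

Let $E$ be an event, measurable with respect to $\bD$, on which the set of vectors $a_e$ is constant. By Propositions~\ref{inlattice} and~\ref{shift}, Lemma~\ref{riesz} applies to the deterministic measures $\nu_n(x):=\PP(E,\,F_n=x)$, $x\in\Lambda_k$. This gives the density of $F$, as well as
\begin{equation}\label{stable}
\sum_x\big|\PP(E,\ F_n=x)-\PP(E,\ [LF]=x)\big|\to0 .
\end{equation}
By additivity, \eqref{stable} holds for every event $E$ measurable with respect to $\bD$.

Take a finite partition of the space of arrays. By \eqref{stable}, we can couple $(X_n,\bD)$ with a second copy $\bD'$ of $\bD$ so that w.h.p.\ $\bD$ and $\bD'$ lie in the same cell and $F_n=[LF']$. Let the partition become finer and $k=k_n$ tend to infinity, both slowly. Then $(X_n,\bD')$ is a good coupling in which $F_n=[LF']$ w.h.p.\ for $k_n$ points.

It remains to pass from $k$ points to $j\le k$ points. Each edge of the larger network is either contained in an edge of the smaller one or has its interior outside it. So the projection onto the first coordinates maps $\Lambda_k$ onto $\Lambda_j$. The corresponding numbers $\delta_r$ agree, and rounding commutes with this projection.\qed

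\subsection{Proof of Theorem~\ref{main}}

We first record that linear relations are exact. Let $c$ be an integer vector. Since $F$ has a conditional density, almost surely $\langle c,F\rangle=0$ implies that $c$ is orthogonal to $\Lambda_k$. By Proposition~\ref{inlattice}, under any good coupling,
\begin{equation}\label{exact}
\PP\big(\langle c,F\rangle=0,\ \langle c,F_n\rangle\ne0\big)\to0 .
\end{equation}

Take the coupling of Theorem~\ref{llt}, and let $\pi_n$ be the conditional law of the pair given by Lemma~\ref{profile}(2). If $(v,x)$ and $(w,y)$ are two samples from $\pi_n$, then $(v,w,v_1,v_2,\dots)$ and $(x,y,x_1,x_2,\dots)$ again form a good coupling. Set
$$G(a,b):=D(a,b)-D(a,x_1)-D(b,x_1),$$
and define $G_n$ in the same way with $d$ and $v_1$.

By (G2), the geodesics from $x$ to $y$ and to $x_1$ share an initial arc. If $x_i$ is close enough to $x$, its geodesics to $y$ and to $x_1$ both pass through the midpoint of this arc, so that $G(x_i,y)=G(x,y)$. Repeating the argument at $y$, we find that almost surely $G(x,y)=G(x_i,x_j)$ for some $i$ and $j$.

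Given $\eps>0$, choose $k$ so that this holds for some $i,j\le k$ with probability at least $1-\eps$. On that event, \eqref{exact} gives $G_n(v,w)=G_n(v_i,v_j)$ w.h.p. Moreover, w.h.p.\ $|G_n(v_i,v_j)-LG(x_i,x_j)|\le3K_k$, while $d(v,v_1)$ and $d(w,v_1)$ are within $1$ of $LD(x,x_1)$ and $LD(y,x_1)$. Hence
$$\limsup_n\PP\big(|d(v,w)-LD(x,y)|>3K_k+2\big)\le\eps ,$$
which proves the theorem.\qed

\section{Closed geodesics}\label{closed}

This section is devoted to Theorem~\ref{spec}. We assume $g\ge1$ and work in a realization until the conclusion.

\subsection{Homotopy classes}

Send each vertex of $\q_n$ to a point of $S$ that is close to it, each edge to a geodesic, and fill in the faces, which is possible for large $n$ because small loops of $S$ are contractible. This defines a continuous map from the surface of $\q_n$ to $S$. Every loop of $S$ is a uniform limit of closed walks, so for large $n$ this map is onto at the level of fundamental groups. Surface groups are Hopfian, so the induced homomorphism is an isomorphism, and we use it to identify the two groups.

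It follows that $\liminf\sys(\q_n)/L\ge\sys(S)$. The two successor geodesics from the two sides of a floor vertex form a loop that crosses the floor once, and such a loop is non-contractible. Hence limits of floor vertices are at distance at least $\sys(S)/2$ from the base point.

\subsection{Confluence of short geodesics}

Miller and Qian \cite[Theorem 1.7]{MQ} proved that, on the Brownian sphere, every geodesic $\eta:[0,T]\to S$ has the following property.
\begin{itemize}
\item[(MQ)] For $0<s<t<T$ and $\eps>0$, every geodesic between points close enough to $\eta(s)$ and $\eta(t)$ contains $\eta([s+\eps,t-\eps])$.
\end{itemize}
To carry this over to positive genus, we use the description of the metric given in \cite[Section 7]{BM}, which extends the definition of the Brownian sphere:
\begin{equation}\label{chain}
D(p(s),p(t))=\inf\Big\{\sum_{i=1}^rD^\circ(s_i,t_i):\ s\simeq s_1,\ t_i\simeq s_{i+1},\ t_r\simeq t\Big\}.
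\end{equation}

\begin{lem}\label{charts}
Almost surely, there is $\delta_0>0$ such that \textup{(MQ)} holds for all geodesics of $S$ of length at most $\delta_0$.
\end{lem}

\begin{proof}
By compactness, it suffices to show that every $y\in S$ is the center of a ball isometric to a ball in a sphere that satisfies (MQ). Choose a base point $\rho\ne y$ with $h:=D(\rho,y)<\sys(S)/2$, so that $y$ is not a limit of floor vertices. If $y$ is in the skeleton, its preimages are interior to a single subtree $T_1$, and we put $m=1$. Otherwise it has $m\le3$ preimages $s_1,\dots,s_m$, with $Z>h$ between consecutive ones, and we take disjoint subtrees $T_1,\dots,T_m$ around them.

Under $\N_0$, choose $m$ points of the tree according to length measure, none of them an ancestor of another. By the spinal decomposition of the Brownian snake, the trees above these points have distribution $\N_0^{\otimes m}$, and the differences of their root labels have a positive density. Given these data, and for any rational $\eps>0$, the following event has positive measure: between consecutive trees, labels stay above the smaller of the two root labels minus $\eps$; and between the last tree and the first one, labels go below all those of the $m$ trees. By (B4), the subtrees $T_1,\dots,T_m$ thus almost surely appear in this manner, with the same relative labels, in the coding of a sphere $S'$ that satisfies (MQ). We take $\eps$ so small that the labels between consecutive trees exceed $h$.

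For points close to $y$, almost optimal chains in \eqref{chain} only use times close to the preimages of $y$, and steps for which $D^\circ$ is small. For such times, the relation $\simeq$ and the small values of $D^\circ$ are determined by $T_1,\dots,T_m$ and their relative labels, in $S$ as well as in $S'$. This gives the required isometry.
\end{proof}

\subsection{Lengths as linear forms}

Fix $\delta>0$ with $100\,\delta<\min(\delta_0,\sys(S))$. A \textbf{pattern} is a geodesic carrying six points $y_{-2},\dots,y_3$ in this order, from one end to the other, with consecutive distances in $[\delta,2\delta]$. Patterns form a compact set. By Lemma~\ref{charts}, there is thus $\eps\in(0,\delta/100)$ with the following property. For every pattern and $-1\le a<b\le2$, each geodesic between points within $\eps$ of $y_a$ and $y_b$ contains the part of the pattern between $y_a$ and $y_b$, except for a length $\delta/10$ at either end.

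Choose $k$ so that $x_1,\dots,x_k$ are $\eps/2$-dense. A cyclic word $w=(i_1,\dots,i_m)$ on $\{1,\dots,k\}$ is \textbf{admissible} if any four consecutive marked points of $w$ are within $\eps$ of the points $y_{-1},\dots,y_2$ of some pattern. Its class is that of the piecewise geodesic loop through these marked points, which is the same in $S$ and, for large $n$, in $\q_n$. We define the linear form
$$\Phi_w(F):=\sum_{a=1}^m\big(F_{i_ai_{a+2}}-F_{i_ai_{a+1}}\big).$$

\begin{lem}\label{forms}
For large $n$ and every nontrivial class $c$,
$$\ell(c)=\min_w\Phi_w(F)\qquad\text{and}\qquad\ell_n(c)=\min_w\Phi_w(F_n),$$
where $w$ ranges over the admissible words of class $c$. Each such word of $m$ letters defines a loop in the network, of length $\Phi_w(F)\ge m\delta/2$, that runs $\Phi_w(a_e)$ times through the edge $e$. Every shortest loop of $S$ in a nontrivial class arises in this way.
\end{lem}

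\begin{proof}
Let $w$ be admissible. To lighten notation, we write $a$ for $i_a$. Let $z_a$ be the midpoint of $\gamma_{a,a+1}$. By the choice of $\eps$, the geodesics $\gamma_{a-1,a+1}$, $\gamma_{a,a+1}$ and $\gamma_{a,a+2}$, as well as the pattern, share an arc of length $\delta/2$ around $z_a$. Therefore
\begin{align*}
D(x_a,x_{a+2})&=D(x_a,z_a)+D(z_a,z_{a+1})+D(z_{a+1},x_{a+2}),\\
D(x_a,x_{a+1})&=D(x_a,z_a)+D(z_a,x_{a+1}).
\end{align*}
Summing over $a$ gives $\Phi_w(F)=\sum_aD(z_a,z_{a+1})$. This is the length of a loop in the class of $w$, and each term is at least $\delta/2$. The same cancellation holds for the indicator functions of the geodesics, which identifies $\Phi_w(a_e)$.

For each pair among the first $k$ marked points, fix a hub of a short arc around the midpoint of their geodesic. By Proposition~\ref{hub}, the two identities also hold in $\q_n$ with hubs in place of midpoints. Only finitely many identities are involved. So for large $n$ and every admissible $w$, $\Phi_w(F_n)$ is the length of a closed walk in the class of $w$.

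Conversely, take a shortest loop of class $c$ in $S$. Its subarcs of length at most $20\delta$ are geodesics. Cut it into pieces with lengths in $[1.2\,\delta,1.8\,\delta]$, and replace each cut point by the nearest of $x_1,\dots,x_k$. The resulting word is admissible and of class $c$. The loop passes through the $z_a$, so it is the loop defined by this word.

The same construction works in $\q_n$, for all $n$ beyond a threshold that does not depend on $c$. Otherwise, we could find for infinitely many $n$ five consecutive pieces of a shortest closed walk, always with the same four inner marked points, such that either these points are not within $\eps$ of a pattern or the walk misses the middle hub. A subsequence of these pieces converges to a pattern, which rules out the first possibility. Proposition~\ref{hub} rules out the second.
\end{proof}

\subsection{Conclusion}

The integer $k$, the admissibility rule and the homotopy classes of words can be chosen as functions of $\bD$. They range over a countable set, the classes being described by a homomorphism between finitely generated groups. By (T), the conclusion of Lemma~\ref{forms} therefore holds w.h.p.\ under the coupling of Theorem~\ref{llt}. On the event $F_n=[LF]$, every admissible word of $m$ letters satisfies
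\begin{equation}\label{ratio}
|\Phi_w(F_n)-L\,\Phi_w(F)|\le2K_km\le\frac{4K_k}{\delta}\,\Phi_w(F).
\end{equation}
The law of $K_k/\delta$ does not depend on $n$. Taking minima over $w$ proves the first part of Theorem~\ref{spec}.

Only finitely many admissible words have $\Phi_w(F)$ below a given bound. By \eqref{ratio}, w.h.p.\ $\sys(\q_n)=\Phi_w(F_n)$ for a non-contractible admissible word with $\Phi_w(F)=\sys(S)$. Since $F$ has a conditional density, the forms of all such words almost surely agree on $\Lambda_k$, hence on every $a_e$. All shortest non-contractible loops of $S$ thus use the same edges. As these loops are simple, there is only one of them, and $\Phi_w(2a_e)=2$ for each of its edges $e$.

We now apply Proposition~\ref{shift} on each of the countably many events where $k$, $w$ and such a vector $a_e$ are fixed. It shows that the law of $\sys(\q_n)$ is within $o(1)$ in total variation of its translate by $2m_n$, whenever $m_n=o(L)$. Moreover, $\sys(\q_n)$ is even, and $\sys(\q_n)/L$ converges in law to $\sys(S)$. Lemma~\ref{riesz} with $\Lambda=2\Z$ and $Q=[0,2)$ gives the second part of Theorem~\ref{spec}.\qed

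\end{document}
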